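\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title[Reflectionless limit points]{The absolutely continuous spectrum of
Schr\"odinger operators with reflectionless limit points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Remling proved that the $\omega$ limit points of a half line potential are
reflectionless on the essential support $\Sigma_{ac}$ of the absolutely
continuous spectrum. We prove the converse, for arbitrary Borel sets: the limit
points are reflectionless on $A$ if and only if one can achieve
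$\Sigma_{ac}=A$ by adding a function that tends to zero. This determines all
pairs of limit sets and sets $\Sigma_{ac}$ that can occur. The basic result
says that a potential that is locally close to the reflectionless class
becomes exactly reflectionless, on a slightly smaller set of energies,
after a uniformly small perturbation.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the relation between the absolutely continuous spectrum of
a half line Schr\"odinger operator
\[
-\frac{d^2}{dx^2}+\mu
\]
and the behavior of its potential at infinity. We work in the setting of
Remling \cite{Rem}. Thus $\mu$ is a uniformly locally bounded measure on
$(0,\infty)$, written $\mu\in\mathcal V^C_+$; for example, it could be a
uniformly locally integrable function. The set of weak $*$ limit points of the
shifts $S_x\mu$, as $x\to\infty$, is denoted by $\omega(\mu)$. We write
$\Sigma_{ac}(\mu)$ for the set where the spectral measure has positive density,
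and $\mathcal R(A)$ for the set of whole line potentials that are
reflectionless on $A$. Relations involving $\Sigma_{ac}$ are understood up to
Lebesgue null sets. Section 2 has the precise definitions.

The main result of \cite{Rem}, Theorem 4.1 there, builds on work of Breimesser
and Pearson \cite{BP}. It states that
\begin{equation}\label{rem}
\omega(\mu)\subset\mathcal R(\Sigma_{ac}(\mu))\qquad(\mu\in\mathcal V^C_+).
\end{equation}
The Jacobi version is in \cite{Remac}. The theorem has since been carried over
to CMV matrices \cite{BRZ}, canonical systems \cite{Ach,BLY}, and matrix valued
operators \cite{Ach2,CF}. All of these results give necessary conditions for
absolutely continuous spectrum. Sufficient conditions have been of a more
special kind. They typically ask for constant or periodic limit points together
with a quantitative hypothesis, such as square summable decay or variation; see
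\cite{DK,KS,LL}.

The set $\omega(\mu)$ does not change if a function tending to zero is added to
$\mu$, while $\Sigma_{ac}$ can be destroyed completely in this way \cite{Pea}.
A converse of \eqref{rem} must therefore allow for such perturbations. We show
that once they are allowed, \eqref{rem} becomes an equivalence.

\begin{Theorem}\label{T1}
Let $\mu\in\mathcal V^C_+$ and let $A\subset\R$ be a Borel set. Then the
following are equivalent:\\
(a) $\omega(\mu)\subset\mathcal R(A)$;\\
(b) there is a real valued $W\in C^\infty[0,\infty)$ with $W(x)\to0$ as
$x\to\infty$ and $\Sigma_{ac}(\mu+W)=A$.
\end{Theorem}

The implication from (b) to (a) is \eqref{rem}; the other one is new. No
regularity of $A$ is assumed. Nothing is required of the spectra of the limit
points outside $A$, or of the rate at which $S_x\mu$ approaches $\omega(\mu)$.

As an application, we can list everything that can happen. A compact, shift
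invariant set $\Omega$ of whole line potentials is called \textit{chain
transitive} if for all $\nu,\nu'\in\Omega$ and $\epsilon>0$, there are
$\nu=\nu_0,\nu_1,\ldots,\nu_k=\nu'$ in $\Omega$, with $k\ge1$, and
$t_i\ge1/\epsilon$ such that $d(S_{t_i}\nu_i,\nu_{i+1})<\epsilon$. Here $d$ is
a metric for the weak $*$ topology. Every $\omega$ limit set of a flow on a
compact metric space has this property \cite{Con}.

\begin{Theorem}\label{T2}
Let $\Omega$ be a set of whole line potentials and let $A\subset\R$ be a Borel
set. There is a $\mu\in\bigcup_C\mathcal V^C_+$ with
\[
\omega(\mu)=\Omega,\qquad\Sigma_{ac}(\mu)=A
\]
if and only if $\Omega$ is a non-empty, compact, shift invariant, chain
transitive subset of some $\mathcal V^C$ and $\Omega\subset\mathcal R(A)$.
\end{Theorem}

Both theorems depend on Theorem \ref{Tstab} below. It says that if all shifts
of a whole line potential are weak $*$ close to $\mathcal R(A)$, then a
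perturbation that is small \textit{uniformly on $\R$} makes the potential
reflectionless on most of $A$. Earlier approximation results for reflectionless
operators on general sets, due to Poltoratski and Remling \cite{PR}, concern
Jacobi matrices and the product topology.

The proof of Theorem \ref{Tstab} is a rapidly convergent iteration, one step of
which is carried out in Section 4. We cut the energy axis into intervals of
length roughly $\ell$ and treat all of them simultaneously. If the reflection
on one interval were simply removed, the effect on the others would decay like
the inverse distance. Summation would then produce a factor $\ln\ell^{-1}$,
which we cannot afford for a general set $A$. Instead, we rotate the reflection
to the ends of the interval, preserving its local $L_2$ norm. This cancels the
slowly decaying term exactly.

Several tools are borrowed. The infinitesimal deformations are derivatives of
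squared solutions, as in inverse spectral theory and the theory of the KdV
equation; see \cite{PT}. The rotation is set up in the local cosine basis of
Coifman and Meyer \cite{CM}. Unwanted absolutely continuous spectrum is removed
in Section 5 by a version of Pearson's sparse perturbations \cite{Pea}, combined
with value distribution as in \cite{BP,Remac}. The theorems are proved in
Section 6.

\section{Potentials and their $m$ functions}
Let $\mathcal V^C$ be the set of signed measures on $\R$ with
$|\mu|(I)\le C\max\{|I|,1\}$ for all intervals $I$. It is a compact metric
space $(\mathcal V^C,d)$ in the topology obtained by testing against $C_c(\R)$.
The subset $\mathcal V^C_+$ consists of the measures that vanish on
$(-\infty,0]$, and $(S_x\mu)(I)=\mu(I+x)$. We write $\mu+W$ for $d\mu+W\,dx$.

For the equation $-f''+f\mu=zf$, we refer to \cite{BAR,Rem}. We take $f'$ right
continuous. The vector $Y=(f',f)^t$ solves
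\[
Y'=\mathcal A(z)Y,\qquad
\mathcal A(z)=\begin{pmatrix}0&\mu-z\\1&0\end{pmatrix};
\qquad\text{we also put }\ \mathsf e=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
The transfer matrix $T(x,y;z)$ maps $Y(y)$ to $Y(x)$. Matrices act on numbers
as linear fractional transformations.

As in \cite{HMR}, we combine the two $m$ functions into one. Let $f$ be the
solution that is square integrable at $+\infty$ if $\im z>0$, and at $-\infty$
if $\im z<0$. Then $M(x,z)=M(x,z;\mu)=f'(x)/f(x)$ maps $\C\setminus\R$
holomorphically to $\C^+$. The potential is \textit{reflectionless} on $A$ if
\[
M(x,t+i0)=M(x,t-i0)\quad\text{for almost every }t\in A.
\]
This condition does not depend on $x$, and it implies that
$M(x,t):=M(x,t+i0)\in\C^+$ almost everywhere on $A$ \cite{Rem}. The set of such
potentials in $\bigcup_C\mathcal V^C$ is $\mathcal R(A)$. The spectral measure
of the half line problem is the measure of the Herglotz function $M(0,\cdot)$.

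Let $\gamma$ be the hyperbolic distance on $\C^+$, with length element
$|dq|/\im q$. We measure reflection by
\[
r(z)=r(z;\mu)=\sup_{x\in\R}\gamma\bigl(M(x,z),M(x,\bar z)\bigr)
\qquad(z\in\C^+).
\]
For fixed $x$, the quantity $\tanh(\gamma/2)$ is the modulus of the generalized
reflection coefficient of \cite{Remrefl}. We will use the identity
\begin{equation}\label{flux}
\frac d{dx}\ln\bigl(|f|^2\im M\bigr)=-\frac{\im z}{\im M}
\end{equation}
and the following standard facts.

(M1) If $z\notin\R$ and a solution satisfies $f'/f\in\C^+$ for all $x$, then
$f'/f=M$.

(M2) For $\mu\in\mathcal V^C$, $x\in\R$, and $z$ in a compact subset of
$\C\setminus\R$, the values $M(x,z)$ stay in a compact subset of $\C^+$. By
\eqref{flux}, $f$ then decays at a uniform exponential rate. Hence
$M(x,z;\mu+W)$ is a differentiable and locally Lipschitz function of
$W\in L_\infty$, uniformly in $x$. Its derivative in the direction $\dot W$ is
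$-f(x)^{-2}\int_x^{\pm\infty}\dot Wf^2$ for $\pm\im z>0$.

(M3) Suppose that $\mu_n\to\mu$ in $\mathcal V^C$ and that $|\mu_n|$ also
converges, as it will on a subsequence. If $x,y$ are not atoms of
$\lim|\mu_n|$, then $T(x,y;z;\mu_n)$ and $M(x,z;\mu_n)$ converge to the
corresponding objects for $\mu$, locally uniformly in $z$. Compare
\cite[Lemma 4.2]{Rem}.

The point $T(0,x;\re z)M(x,z)$ moves with hyperbolic speed $|\im z|/\im M$, and
real matrices act as isometries. So $\gamma(M(x,z),M(x,\bar z))$ is Lipschitz in
$x$, uniformly in the situation of (M2). Together with (M3), this gives:

(M4) $\gamma(M(0,z;\mu),M(0,\bar z;\mu))$ is continuous on
$\mathcal V^C\times\C^+$.

A \textit{frame} at $q\in\C^+$ is a matrix $F=G\mathcal C$, where
$G\in SL(2,\R)$, $Gi=q$, and $\mathcal C\in SU(2)$ represents
$p\mapsto i(1+p)/(1-p)$. It maps the unit disk onto $\C^+$, with $F0=q$. If
$Y=FZ$, then
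\begin{equation}\label{fluxZ}
2\im(Y_1\overline{Y_2})=|Z_2|^2-|Z_1|^2 .
\end{equation}
We identify a traceless matrix $X$ with the vector field
$X[p]=X_{12}+2X_{11}p-X_{21}p^2$ that it generates. Put
$\|X\|_q=\|F^{-1}XF\|$, with $F$ a frame at $q$. Then
\begin{equation}\label{norms}
\frac{|X[q]|}{\im q}\le2\|X\|_q,\qquad
\|X\|_q\le e^{\gamma(q,q')}\|X\|_{q'} .
\end{equation}
In a frame, complex conjugation of matrices becomes the operation
\[
(c_0+c_1p+c_2p^2)^\dagger=-\bar c_2-\bar c_1p-\bar c_0p^2 .
\]

We denote harmonic measure on $\R$, seen from $z\in\C^+$, by $\omega_z$. Unless
stated otherwise, $c$ stands for absolute constants.

\begin{Lemma}\label{Lharm}
(a) If $\mu\in\mathcal R(A)$, then $\tanh(r(z)/2)\le2\omega_z(A^c)$.\\
(b) Let $A$ be bounded, $|A\setminus A_n|\to0$, and
$\mu_n,\nu_n\in\mathcal R(A_n)$. If
$\gamma(M(0,z;\mu_n),M(0,z;\nu_n))\to0$ for every $z\in\C^+$, then
$\gamma(M(0,t;\mu_n),M(0,t;\nu_n))\to0$ in measure on $A$.
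\end{Lemma}
\begin{proof}
Let $\mu\in\mathcal R(A)$ and let $F$ be a frame at $M(x,z)$. The functions
$g_+(\zeta)=F^{-1}M(x,\zeta)$ and $g_-(\zeta)=F^{-1}M(x,\bar\zeta)$ are harmonic
on $\C^+$ and bounded by $1$. Their boundary values agree on $A$, and
$g_+(z)=0$. This gives (a).

Moreover, $g_+\overline{g_-}$ is holomorphic and vanishes at $z$, so
$\int_A|g_+|^2\,d\omega_z\le\omega_z(A^c)$. In the situation of (b), let
$D_n(t)$ be the distance in question, measured in the metric $\tanh(\gamma/2)$,
for $t\in A\cap A_n$, and put $D_n=0$ elsewhere. The estimate just proved shows
that $\limsup\int D_n\,d\omega_z\le2\omega_z(A^c)^{1/2}$. Integrate this over
$z=t+iy$, $t\in A$, to obtain
\[
\limsup_{n\to\infty}\int D_n(t)\,dt\le3\int_A\omega_{t+iy}(A^c)^{1/2}\,dt .
\]
The right-hand side tends to zero as $y\to0$.
\end{proof}

\begin{Lemma}\label{Lpos}
Let $t_j\in\R$ be $2\ell$-separated points with $r(t_j+i\ell/2)\le1$. If
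$\im z\ge\ell$, then
\[
\sum_j\frac{\ell\im z}{|z-t_j|^2}\,
e^{\gamma(M(x,z),M(x,t_j+i\ell/2))}\le c .
\]
\end{Lemma}
\begin{proof}
Take $G\in SL(2,\R)$ with $GM(x,z)=i$. Then $m(\zeta)=GM(x,\zeta)$ and
$n(\zeta)=-\overline{GM(x,\bar\zeta)}$ are Herglotz functions, and
\begin{equation}\label{defu}
u=\im\frac{mn-1}{m+n}=\frac{(1+|n|^2)\im m+(1+|m|^2)\im n}{|m+n|^2}
\end{equation}
is positive and harmonic, with $u(z)=1$. At a point where
$\gamma(m,-\bar n)\le1$, we have $e^{\gamma(i,m)}\le(1+|m|^2)/\im m\le cu$. Now
bound $u(z)$ from below by the Poisson integral over the line
$\im\zeta=\ell/2$, and use Harnack's inequality on the segments
$|\re\zeta-t_j|\le\ell$.
\end{proof}

\section{Almost reflectionless potentials}
If $r$ is small at a single point $t+i\ell$, then at energies $z=t+\ell w$ the
equation is close to a free one, after a change of variables. Let
$J=\operatorname{diag}(1,-1)$.

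\begin{Lemma}\label{Lnf}
Suppose that $r(t+i\ell)\le\epsilon\le1$. Let $q(x)$ be the hyperbolic midpoint
of $M(x,t\pm i\ell)$, and introduce a new variable by
$d\tau=\ell\,dx/\im q(x)$. There are frames $F(x)$ at $q(x)$ and a function
$\rho$ with $|\rho|\le\epsilon$ such that the substitution
\[
Y=\Phi Z,\qquad\Phi(x,w)=F(x)e^{w\Xi},\qquad
\Xi=\begin{pmatrix}0&-i\rho\\i\bar\rho&0\end{pmatrix}
\]
transforms the equation at $z=t+\ell w$ into
\begin{equation}\label{nf}
\frac{dZ}{d\tau}=\Bigl(-\frac{iw}2J+\mathcal E(\tau,w)\Bigr)Z .
\end{equation}
Here $\mathcal E$ is traceless, and for $|w|\le1/\epsilon$,
\[
\|\mathcal E\|\le c\epsilon(1+|w|)^2,\qquad
|\mathcal E_{12}+(1+w^2)\rho|\le c\epsilon^2(1+|w|)^3 .
\]
\end{Lemma}
\begin{proof}
By (M2), $\tau$ is a bi-Lipschitz function of $x$. Let $T=T(x,0;t)$. Then
$T^{-1}Y$ solves a system with the continuous coefficient
$-\ell wT^{-1}\mathsf eT$. Thus the curves $T^{-1}M(x,t\pm i\ell)$ and their
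midpoint are $C^1$. Choose $C^1$ frames $F_0$ along this midpoint. After
multiplying by a diagonal unitary matrix, we may assume that $F_0^{-1}F_0'$ is
off-diagonal. Put $F=TF_0$.

The vector field of $-F^{-1}\mathsf eF$ is $i(u-2p+\bar up^2)/(2\im q)$, with
$|u|=1$. So the Riccati equation for $p=F^{-1}(f'/f)$ has the form
\[
\dot p=a-\bar ap^2+\frac{iw}2(u-2p+\bar up^2),
\]
where the dot means $d/d\tau$. For $w=\pm i$, it has solutions $\pm\rho$ with
$|\rho|\le\epsilon/4$, by the choice of $q$. Adding and subtracting these two
equations, we find that
\[
a-\bar a\rho^2=-\rho,\qquad2\dot\rho=-u-\bar u\rho^2 .
\]
Hence $\|\dot\Xi\|\le1$, and with
$\Xi_1=\left(\begin{smallmatrix}0&\rho\\\bar\rho&0\end{smallmatrix}\right)$,
the coefficient matrix of the system for $F^{-1}Y$ is
\[
-\frac{iw}2J-\Xi_1+w\dot\Xi+O(\epsilon^2(1+|w|)).
\]
The further substitution $e^{w\Xi}$ removes $w\dot\Xi$ and gives
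\[
\mathcal E=-(1+w^2)\Xi_1-\frac{w^2}2[\Xi,\dot\Xi]+O(\epsilon^2(1+|w|)^3).
\]
The commutator is diagonal, so both bounds follow.
\end{proof}

For a measure $\kappa$, write
\[
(G_w\kappa)(\tau)=
\begin{cases}
-\int_{(\tau,\infty)}e^{iw(\tau'-\tau)}\,d\kappa(\tau')&\im w>0,\\[3pt]
\phantom{-}\int_{(-\infty,\tau]}e^{iw(\tau'-\tau)}\,d\kappa(\tau')&\im w<0.
\end{cases}
\]
In this section and the next, $h=\min\{1,|\im w|\}$.

\begin{Lemma}\label{Lric}
Consider \eqref{nf}, with additional jumps $Z(\xi)=K_\xi Z(\xi-)$ at a discrete
set of points. Suppose that $\|\mathcal E\|\le\beta$ and
$\sum_{n<\xi\le n+1}\|K_\xi-1\|\le\beta$ for all $n\in\Z$. If $\beta/h$ is below
a suitable absolute constant, then there is a solution for which $p=Z_1/Z_2$
satisfies
\[
|p|\le\frac{c\beta}h,\qquad|p-G_w\kappa|\le\frac{c\beta^2}{h^2},\qquad
\kappa=\mathcal E_{12}\,d\tau+\sum(K_\xi)_{12}\delta_\xi .
\]
\end{Lemma}
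\begin{proof}
The Riccati equation reads $\dot p=-iwp+\kappa+\mathcal N(p)$, where
\[
\mathcal N(p)=(2\mathcal E_{11}p-\mathcal E_{21}p^2)\,d\tau+
\sum\bigl(K_\xi p(\xi-)-p(\xi-)-(K_\xi)_{12}\bigr)\delta_\xi .
\]
Use the norm $\sup_n|\cdot|((n,n+1])$ on measures. On $\|p\|_\infty\le1$, the map
$\mathcal N$ has Lipschitz constant at most $c\beta$, and
$\|\mathcal N(0)\|\le c\beta^2$. The operator $G_w$ maps into the bounded
functions, with norm at most $c/h$. Now solve $p=G_w(\kappa+\mathcal N(p))$ by
the contraction principle.
\end{proof}

Combine the two lemmas, without jumps, and use (M1). We see that if
$r(t+i\ell)\le\epsilon$, then
\begin{equation}\label{slow}
\gamma\bigl(M(x,t+\ell w),M(x,t+i\ell)\bigr)\le c\epsilon(1+|w|)^2/h
\qquad(w\notin\R),
\end{equation}
provided that the right-hand side is small enough. In particular, we can fix an
absolute constant $0<\alpha<1/3$ such that
\begin{equation}\label{alpha}
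r(t+iy)\le3\alpha\quad\Longrightarrow\quad
\gamma\bigl(M(x,t+iy),M(x,t+2iy)\bigr)\le\frac{\ln2}{10}.
\end{equation}

\section{Reducing the reflection}
Here is one step of the iteration. It is essential that $\ell$ may be
arbitrarily small compared to $\epsilon$.

\begin{Proposition}\label{Pstep}
Given $C>0$, $R\ge1$, $0<y_0\le1$, the following holds for all sufficiently
small $\epsilon$ and all $0<\ell\le\epsilon$. Let $\mu\in\mathcal V^C$, let
$E\subset[-R,R]$ be compact, and suppose that for $t\in E$,
\[
r(t+i\ell)\le\epsilon,\qquad r(t+iy)\le2\alpha\quad(\ell\le y\le y_0).
\]
Then there are a real $W$ with $\|W\|_\infty\le\epsilon^{1/2}$ and a compact set
$E'\subset E$ with $|E\setminus E'|\le cR/\ln\epsilon^{-1}$ such that
$r'=r(\cdot\,;\mu+W)$ satisfies, for $t\in E'$ and with
$\ell'=\epsilon^{1/5}\ell$,
\begin{align}
r'(t+i\ell')&\le\epsilon^{11/10},\label{c1}\\
r'(t+iy)&\le\epsilon^{1/2}&&(\ell'\le y\le2\ell),\label{c2}\\
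r'(t+iy)&\le r(t+iy)+\epsilon^{1/2}&&(2\ell\le y\le y_0).\label{c3}
\end{align}
The set $E'$ depends only on $E,\ell,\epsilon$.
\end{Proposition}
\begin{proof}
We write $a\lesssim b$ or $a=\tO(b)$ if $|a|\le\epsilon^{-o(1)}b$ as
$\epsilon\to0$, where the $o(1)$ depends only on $\epsilon,C,R,y_0$.

\textit{Step 1: Preparations.}
By \cite{CM}, there is a real $b\in C_c^\infty(-1/2,3/2)$ such that the functions
$\psi_k(\tau-n)$, $k\ge0$, $n\in\Z$, with
\[
\psi_k(\tau)=\sqrt2\,b(\tau)\cos\pi(k+\tfrac12)\tau ,
\]
form an orthonormal basis of $L_2(\R)$. We use the notation
\[
\langle v,\phi\rangle=\int v\bar\phi,\qquad
\widehat\phi(w)=\int\phi(\tau)e^{iw\tau}\,d\tau,\qquad
\phi^*(w)=\overline{\widehat\phi(\bar w)} .
\]
Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$, $\int\chi=1$. Let $H$ be
the smallest integer $\ge\ln\epsilon^{-1}$ such that the Fourier transforms of
$b$ and of all $b\,\chi(\cdot-\tau)$ are bounded by $\epsilon^2|w|^{-4}$ on
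$|\re w|\ge H$, $|\im w|\le1$. These transforms decay faster than any power,
uniformly in $\tau$, so $H\lesssim1$. Put
\[
N=H^2,\qquad L=\pi(N+1)+H,\qquad
\mathcal H=\operatorname{span}_\C\{\psi_0,\ldots,\psi_N\}\subset L_2(\R).
\]
If $\phi\in\mathcal H$, $\|\phi\|\le1$, and $|\im w|\le1$, then
\begin{equation}\label{tail}
\widehat\phi(w)\lesssim1,\qquad\text{and}\qquad
\widehat\phi(w)\lesssim\epsilon^2|w|^{-4}\quad\text{if }|\re w|\ge L .
\end{equation}

Let $t_j=2j(L+2)\ell$. We use only the finitely many $j\in\Z$ with
$\operatorname{dist}(t_j,E)\le(L+2)\ell$. The set
\[
E'=\{t\in E:|t-t_j|\le(\pi N-H)\ell\text{ for some }j\}
\]
satisfies $|E\setminus E'|\le cR/H$, as required.

By \eqref{slow}, $r(t_j+i\ell)\lesssim\epsilon$. So Lemma \ref{Lnf} provides
$\tau_j,F_j,\Phi_j$, and $\rho_j\lesssim\epsilon$. These belong to the original
potential $\mu$ and will not change. We call the points $x_{jn}=\tau_j^{-1}(n)$,
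$n\in\Z$, \textit{marked}. By adding constants to the $\tau_j$, we arrange that
the marked points are all distinct and are not atoms of $\mu$.

Consider the distribution $v_j=\ddot\rho_j-\rho_j$ and the vectors
\[
u_{jn}=\sum_{k=0}^N\langle v_j,\psi_k(\cdot-n)\rangle\psi_k\in\mathcal H,
\qquad\|u_{jn}\|\lesssim\epsilon .
\]
Choose a unit vector $a=a_{jn}\in\mathcal H$ with
$\re\langle a,\psi_N\rangle=0$ and $u_{jn}\in\R a+\R\psi_N$. Then choose
$\theta=\theta_{jn}\in[-\pi,\pi]$ so that the rotation
\begin{equation}\label{rot}
\frac{du}{ds}=\theta\bigl(\re\langle u,a\rangle\,\psi_N-
\re\langle u,\psi_N\rangle\,a\bigr),\qquad u(0)=u_{jn},
\end{equation}
has $u(1)\in\R\psi_N$. We will now realize these rotations, approximately, by a
flow of potentials.

\textit{Step 2: The flow.}
Its variables are a bounded real function $W$ and a bounded family of frames
$F_\xi$, one for each marked point. From now on, $M$, $T$, $\mathcal A$, $r$
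refer to $\mu+W$. Let $\Gamma$ consist of the segment from $-L-i$ to $L-i$ and
the segment from $L+i$ to $-L+i$. For $\xi=x_{jn}$, put
\[
p_\xi(\zeta)=F_\xi^{-1}M(\xi,t_j+\ell\zeta),\qquad
\Lambda_k(g)=\frac1{2\pi}\int_\Gamma g(\zeta)p_\xi(\zeta)^k\,d\zeta .
\]
Let $g^0$ be equal to $\pi/L$ on the lower segment and to zero on the upper one.
Then $\Lambda_0(g^0)=1>|\Lambda_2(g^0)|$. So for $\phi\in\mathcal H$, there is a
unique $c_\phi\in\C$ for which $g_\phi=\phi^*+c_\phi g^0$ satisfies
\begin{equation}\label{con1}
\Lambda_0(g_\phi)+\overline{\Lambda_2(g_\phi)}=0 .
\end{equation}
The functional $\lambda(\phi)=\re\Lambda_1(g_\phi)$ is real linear. We define
\begin{equation}\label{eta}
\eta=\eta_{jn}=\theta\bigl(\lambda(a)\psi_N-\lambda(\psi_N)a\bigr),
\qquad\text{so that}\quad\lambda(\eta)=0 .
\end{equation}
Let $\Theta_\xi(\zeta)$ be the nilpotent matrix with vector field
$-(2\pi i)^{-1}g_\eta(\zeta)(p-p_\xi(\zeta))^2$, and put
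\begin{gather*}
\widetilde Q_\xi(w)=\int_\Gamma\frac{\Theta_\xi(\zeta)}{\zeta-w}\,d\zeta+
\Bigl(\int_\Gamma\frac{\Theta_\xi(\zeta)}{\zeta-\bar w}\,d\zeta\Bigr)^\dagger,\\
Q_\xi(t_j+\ell w)=F_\xi\widetilde Q_\xi(w)F_\xi^{-1}.
\end{gather*}
The vector field of $\int_\Gamma\Theta_\xi$ is
$i(\Lambda_0p^2-2\Lambda_1p+\Lambda_2)$, with $\Lambda_k=\Lambda_k(g_\eta)$.
Thus \eqref{con1} and \eqref{eta} say exactly that
\begin{equation}\label{zero}
\int_\Gamma\Theta_\xi\,d\zeta+\Bigl(\int_\Gamma\Theta_\xi\,d\zeta\Bigr)^\dagger=0 .
\end{equation}
This is the cancellation mentioned in the introduction.

Next, transport $\Theta_\xi$ in the direction in which it decays. With
$T=T(x,\xi;t_j+\ell\zeta)$, let
\[
X_\xi(x,\zeta)=TF_\xi\Theta_\xi(\zeta)F_\xi^{-1}T^{-1}\times
\begin{cases}-1&\im\zeta=1,\ x\ge\xi,\\
\phantom{-}1&\im\zeta=-1,\ x<\xi,\\
\phantom{-}0&\text{otherwise.}\end{cases}
\]
Where it is non-zero, this matrix is nilpotent with range spanned by $(f',f)^t$,
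where $f$ is the decaying solution at $z=t_j+\ell\zeta$. By \eqref{fluxZ},
$\|X_\xi\|_{M(x,z)}$ is a constant multiple of $|f|^2\im M$ there. So it decays
exponentially, at the rate given by \eqref{flux}. Put $X^j=\sum_nX_{x_{jn}}$ and
\begin{gather*}
B^0(x,z)=\ell\sum_j\int_\Gamma\Bigl(\frac{X^j(x,\zeta)}{t_j+\ell\zeta-z}
+X^j_{21}(x,\zeta)\,\mathsf e\Bigr)d\zeta,\\
B(x,z)=B^0(x,z)+\overline{B^0(x,\bar z)},\qquad
\dot W(x)=8\ell\re\sum_j\int_\Gamma X^j_{11}(x,\zeta)\,d\zeta .
\end{gather*}
If $X$ is traceless and $X'=[\mathcal A(z_0),X]$, then $X_{21}'=2X_{11}$, and
$\widetilde X=X/(z_0-z)+X_{21}\mathsf e$ satisfies
$\widetilde X'-[\mathcal A(z),\widetilde X]=4X_{11}\mathsf e$. At an atom of
$\mu$, both $X$ and $\widetilde X$ are conjugated by $1+\mu(\{x\})\mathsf e$.
Therefore, with $T=T(x,y;z)$,
\begin{equation}\label{zc}
(T^{-1}BT)'=\dot W\,T^{-1}\mathsf eT,\qquad B(\xi-,z)-B(\xi,z)=Q_\xi(z).
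\end{equation}
The first identity holds between marked points. The second one holds at marked
points and uses \eqref{zero}.

The flow is defined by
\[
\partial_sW=\dot W,\qquad\partial_sF_\xi=B(\xi,t_j)F_\xi\quad(\xi=x_{jn}),
\]
with $W=0$ and $F_\xi=F_j(\xi)$ at $s=0$. Since $B(\xi,t_j)$ is real and
traceless, frames stay frames. The formulas also make sense for
$F_\xi=G_\xi\mathcal C$ with $G_\xi$ real and $\det G_\xi\ge1/2$. By (M2) and the
formula $f(x)/f(\xi)=\exp\int_\xi^xM$, the right-hand sides are bounded and
Lipschitz in the supremum norm on bounded sets of such data. The constants here
may depend on $\ell$. So the solution exists as long as $W$ and the frames stay
bounded.

For $|\im z|<\ell$, define $P(x,z)$ by $\partial_sP=BP$, with $P=1$ at $s=0$. Put
\[
F^s_j(x)=P(x,t_j)F_j(x),\qquad q_j(x)=M(x,t_j+i\ell/2).
\]
Then $F_j^s(x)$ is a frame, and $F_j^s(\xi)=F_\xi$ for $\xi=x_{jn}$.

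\textit{Step 3: A priori bounds.}
Let $\delta=\epsilon^{9/10}$ and $\sigma=\epsilon^{19/20}$. We claim that for
$0\le s\le1$ and all $x,j,n$,
\begin{gather}
\|W\|_\infty\le1,\qquad\|\eta_{jn}\|\le\sigma,\label{B1}\\
\gamma\bigl(M(x,t_j\pm i\ell/2),F_j^s(x)0\bigr)\le\delta,\label{B2}\\
\frac12\le\int_{x_{jn}}^{x_{j,n+1}}\frac{\ell\,dx}{\im q_j(x)}\le2,\label{B3}\\
r(t+iy)\le3\alpha\qquad(t\in E,\ 2\ell\le y\le y_0).\label{B4}
\end{gather}
At $s=0$ these hold with room to spare. Indeed, \eqref{slow} shows that the
distances in \eqref{B2}, the functions $p_\xi$ on $\Gamma$, and thus the
$\eta_{jn}$ are then $\tO(\epsilon)$. All quantities are continuous in $s$,
uniformly in the other variables, and \eqref{B1}, \eqref{B2} keep $W$ and the
frames bounded. It therefore suffices to assume \eqref{B1}--\eqref{B4} on an
interval $[0,s_*]\subset[0,1]$ and to improve each bound there. This will be
done by the end of Step 6. We first draw some conclusions from the assumptions.

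By \eqref{B2} and \eqref{slow},
\begin{equation}\label{near}
\gamma\bigl(M(x,t_j+\ell w),F_j^s(x)0\bigr)\lesssim\delta/h
\qquad(|w|\le2L,\ h\ge\epsilon^{1/5}).
\end{equation}
Next, let $z$ be one of the points $t_k+i\ell/2$, or a point $t+iy$ as in
\eqref{B4}. Then
\begin{equation}\label{hol}
e^{\gamma(M(x,z),q_j(x))}\lesssim D^{1/5},\qquad D=|z-t_j|/\ell .
\end{equation}
To see this, recall that $M(x,\cdot)$ does not increase hyperbolic distances. At
the cost of a factor $\tO(1)$, we may thus replace both arguments by points as in
\eqref{B4}. Move these up vertically to a common height that is $\tO(D\ell)$ and
exceeds their horizontal distance. By \eqref{alpha}, each doubling of the height
below $y_0$ contributes at most $(\ln2)/10$. The rest of the connecting path has
length bounded in terms of $R$ and $y_0$.

We turn to $Q_\xi$. We have $p_\xi\lesssim\delta$ on $\Gamma$, and
$\Lambda_0(\phi^*)\lesssim\epsilon^2\|\phi\|$ by Cauchy's theorem and
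\eqref{tail}. Hence $c_\phi\lesssim\delta^2\|\phi\|$, and the vector field of
$\Theta_\xi$ is $-(2\pi i)^{-1}\eta^*(\zeta)p^2$, up to $\tO(\delta^2)$ in each
coefficient. Extend the segments to full lines and use Cauchy's formula and
\eqref{tail}. This gives
\begin{equation}\label{Qin}
\widetilde Q_\xi(w)=\begin{pmatrix}0&\widehat\eta(w)\\\eta^*(w)&0\end{pmatrix}
+\tO(\delta^2)\qquad(|\im w|\le1/2).
\end{equation}
If we instead close $\Gamma$ by vertical segments, we find that
$\widetilde Q_\xi\lesssim\delta^2$ on the boundary of the rectangle
$\Pi=\{|\re w|<L+1,\ |\im w|<2\}$. By \eqref{zero}, $w^2\widetilde Q_\xi(w)$ is
holomorphic at infinity. The maximum principle now shows that
\begin{equation}\label{Qout}
\|\widetilde Q_\xi(w)\|\lesssim\delta^2|w|^{-2}\qquad(w\notin\Pi).
\end{equation}

Finally, by \eqref{flux}, \eqref{B1}, \eqref{B3}, and \eqref{near}, the series
defining $X^j$ is dominated by a geometric series, and
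$\|X^j(x,\zeta)\|_{q_j(x)}\lesssim\sigma$. We insert this into the definitions of
$\dot W$ and $B$, and use \eqref{norms} and Lemma \ref{Lpos} at the points $i$,
$z$, and $t_j+i\ell$, respectively. With
$\Pi_0=\{|\re w|\le L,\ |\im w|\le1/2\}$, the result is
\begin{align}
\|\dot W\|_\infty&\lesssim\sigma,\label{Wdot}\\
\|B(x,z)-B(x,\bar z)\|_{M(x,z)}&\lesssim\sigma&&(\im z\ge2\ell),\label{Bfar}\\
\|B(x,t_j+\ell w)-B(x,t_j)\|_{q_j(x)}&\lesssim\sigma&&(w\in\Pi_0).\label{Bnear}
\end{align}
In \eqref{Wdot}, we also used (M2) at $z=i$. In the two differences, the terms
with $\mathsf e$ cancel, and the difference of the Cauchy kernels is $\tO(1)$
times the kernel of Lemma \ref{Lpos}. Note that \eqref{Wdot} gives
$\|W\|_\infty\le\epsilon^{1/2}$, which improves the first half of \eqref{B1}.

\textit{Step 4: Heights above $2\ell$.}
Let $z=t+iy$ be as in \eqref{B4}. Since $f^2B[M]=\det(BY,Y)$, it follows from
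\eqref{zc} that $(f^2B[M])'=\dot Wf^2$ between marked points. So, by (M2),
\[
\partial_sM(x,z)=B(x,z)[M(x,z)]-\sum_{\xi>x}\frac{f(\xi)^2}{f(x)^2}\,
Q_\xi(z)[M(\xi,z)] .
\]
Divide by $\im M(x,z)$ to obtain hyperbolic lengths, and write
$D_j=|z-t_j|/\ell$. By \eqref{flux}, \eqref{norms}, \eqref{hol}, \eqref{Qout},
the term with $\xi=x_{jn}$ has length
\[
\lesssim\delta^2D_j^{-9/5}\exp\Bigl(-\int_x^\xi\frac{y\,dx'}{\im M(x',z)}\Bigr).
\]
By \eqref{B3} and \eqref{hol}, the integral grows by $\gtrsim D_j^{-1/5}$ when
$n$ increases by one. The whole sum thus has length
$\lesssim\delta^2\sum_jD_j^{-8/5}\lesssim\delta^2$.

The same argument applies to $\bar z$, with a sum over $\xi\le x$, because
$M(x,\bar z)$ is within distance $3\alpha$ of $M(x,z)$. The real matrix
$\frac12(B(x,z)+B(x,\bar z))$ generates isometries and does not change the
distance between these two points. What remains of $B$ is controlled by
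\eqref{Bfar}. Therefore this distance changes at a rate $\tO(\sigma)$. This
improves \eqref{B4}, and at $s=1$ it will give \eqref{c3}.

\textit{Step 5: Heights below $\ell/2$.}
Fix $j$, let $w\in\Pi_0$, $z=t_j+\ell w$, $\tau=\tau_j(x)$, and put
\[
\Psi(x,w)=P(x,z)\Phi_j(x,w),\qquad U(x,w)=F_j^s(x)^{-1}\Psi(x,w).
\]
Then $U$ is holomorphic in $w$. It equals $1+\tO(\epsilon)$ at $s=0$, and
\[
\partial_sU=(F_j^s)^{-1}\bigl(B(x,z)-B(x,t_j)\bigr)F_j^s\,U .
\]
So $U=1+\tO(\sigma)$, by \eqref{Bnear}.

Between marked points, \eqref{zc} gives $\partial_sT=B(x,z)T-TB(y,z)$. This means
that $P(x,z)^{-1}TP(y,z)$ is independent of $s$. Thus the substitution $Y=\Psi Z$
transforms the equation for $\mu+W$ into the \textit{original} system \eqref{nf},
with jumps $K_\xi=\Psi(\xi)^{-1}\Psi(\xi-)$ inserted at the marked points. These
satisfy
\[
\partial_sK_\xi=\Psi(\xi)^{-1}Q_\xi(z)\Psi(\xi)K_\xi,\qquad K_\xi|_{s=0}=1 .
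\]
For $\xi=x_{jn}$, we obtain from \eqref{Qin} that
\[
K_\xi=1+\tO(\sigma),\qquad(K_\xi)_{12}=\widehat\phi_n(w)+\tO(\delta^2),\qquad
\phi_n:=\int_0^s\eta_{jn}\,ds' .
\]
For $\xi=x_{km}$ with $k\ne j$, \eqref{hol} and \eqref{Qout} give
$\|K_\xi-1\|\lesssim\delta^2|j-k|^{-9/5}$. By \eqref{B3} and \eqref{hol}, an
interval $(x_{jn},x_{j,n+1}]$ contains $\tO(|j-k|^{1/5})$ such points. So the
jumps with $k\ne j$ have total size $\tO(\delta^2)$ on this interval.

If $h\ge\epsilon^{1/5}$, Lemma \ref{Lric} now applies with $\beta\lesssim\sigma$.
Since $U$ is close to $1$, (M1) shows that the solution it provides is
$\Psi^{-1}M$. Apply $U$ to this solution. We conclude that
$p(x,w)=F_j^s(x)^{-1}M(x,z)$ satisfies
\begin{equation}\label{lin}
p\lesssim\sigma/h,\qquad p=p_0+U_{12}+\tO(\delta^2/h^2),
\end{equation}
where
\[
p_0(\tau,w)=G_w\Bigl(-(1+w^2)\rho_j\,d\tau+
\sum_n\widehat\phi_n(w)\delta_n\Bigr)(\tau).
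\]
The first bound improves \eqref{B2}. To improve \eqref{B3}, take $w=i/2$. By
\eqref{fluxZ}, $2|f|^2\im M=(1+o(1))|Z_2|^2$. From $\tau=n$ to $\tau=n+1$, the
quantity $|Z_2|^2$ is multiplied by $e^{-1/2}(1+o(1))$. So \eqref{flux} shows
that the integral in \eqref{B3} is $1+o(1)$.

\textit{Step 6: The rotations.}
We now compute $\lambda$ at $\xi=x_{jn}$. Let $\phi\in\mathcal H$, $\|\phi\|=1$.
Each of the following operations changes $\Lambda_1(g_\phi)$ by $\tO(\delta^2)$,
in view of \eqref{tail} and \eqref{lin}. Replace $g_\phi$ by $\phi^*$. Move the
two segments to $\im w=\pm1/2$. Replace $p_\xi$ by $p_0+U_{12}$. Drop $U_{12}$,
which is holomorphic on $\Pi_0$. Extend the segments to full lines, on which
$p_0\lesssim1+|w|^2$.

The remaining integral is evaluated by Fourier inversion. On any horizontal line,
$(2\pi)^{-1}\int\phi^*(w)e^{iw\tau}\,dw=\overline{\phi(\tau)}$, and the two lines
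contribute the two half lines in the definition of $G_w$. With
$v^s=v_j+\sum_m\phi_m(\cdot-m)$, we obtain
\[
\Lambda_1(g_\phi)=\langle v^s,\phi(\cdot-n)\rangle+\tO(\delta^2)
=\langle u_{jn}+\phi_n,\phi\rangle+\tO(\delta^2).
\]
Compare \eqref{eta} with \eqref{rot}. We see that $u_{jn}+\phi_n(s)$ solves
\eqref{rot} with an additional forcing term $\tO(\delta^2)$. So it stays within
$\tO(\delta^2)$ of the exact rotation. In particular,
$\|\eta_{jn}\|\lesssim\epsilon$, which improves the second half of \eqref{B1}.

This completes the continuity argument. The flow exists up to $s=1$, and all the
estimates hold there. We take $W$ at $s=1$. Then \eqref{c3} follows from Step 4,
and \eqref{c2} follows from \eqref{near}. By the choice of $\theta_{jn}$,
\begin{equation}\label{killed}
\langle v^1,\psi_k(\cdot-n)\rangle\lesssim\delta^2\qquad(0\le k<N,\ n\in\Z).
\end{equation}

\textit{Step 7: Proof of \eqref{c1}.}
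Let $w=w_0+ih$, with $h=\epsilon^{1/5}$ and $w_0$ real, $|w_0|\le\pi N-H$. We must
estimate $p(x,w)-p(x,\bar w)$, and we use \eqref{lin}. Cauchy's estimate gives
$U_{12}(x,w)-U_{12}(x,\bar w)\lesssim\sigma h$. Put $e_h(\tau')=e^{-h|\tau'|}$ and
$\varphi(\tau')=e^{iw_0(\tau'-\tau)}e_h(\tau'-\tau)$. Then
\begin{equation}\label{pair}
p_0(\tau,\bar w)-p_0(\tau,w)=\int v^1\varphi+\tO(\sigma h),
\end{equation}
where the two derivatives in $v^1$ are moved to $\varphi$. This is immediate from
the definition of $p_0$. The error comes from the point mass $-2h\delta_\tau$ of
$\ddot\varphi$, and from the at most two indices $m$ for which the support of
$\phi_m(\cdot-m)$ reaches across $\tau$.

Split $\varphi=\varphi_1+\varphi_2$ according to
$e_h=e_h*\chi+(e_h-e_h*\chi)$. The measure $\ddot e_h$ has total mass $4h$ in
absolute value, and $\chi$ is even. So $e_h-e_h*\chi$ and its first two
derivatives have mass $O(h)$, and $\int v^1\varphi_2\lesssim\sigma h$.

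The function $\varphi_1$ is a superposition, of total weight $2/h$, of functions
$e^{iw_0\tau'}\chi(\tau'-\tau_0)$. Expand such a function in the basis
$\psi_k(\cdot-n)$. Only boundedly many $n$ occur, and the series converges in
$C^2$. The coefficients are bounded, and for $k\ge N$ they are
$\tO(\epsilon^2k^{-4})$, by the choice of $H$. The coefficients of $v^1$ satisfy
\eqref{killed} for $k<N$ and are $\tO(k^2)$ for $k\ge N$. Hence
$\int v^1\varphi_1\lesssim\delta^2/h$. Altogether,
\[
r'(t_j+\ell w)\lesssim\sigma h+\delta^2/h^2=\epsilon^{23/20}+\epsilon^{7/5},
\]
and \eqref{c1} follows.
\end{proof}

\section{Sparse perturbations}
To obtain equality in Theorem \ref{T1}(b), we must also be able to remove
absolutely continuous spectrum from one set while keeping it on another. In this
section, constants may depend on $\mu$ and on the sets involved.

\begin{Lemma}\label{Lsparse}
Let $K_1,K_2$ be disjoint compact sets, $K=K_1\cup K_2$, and suppose that
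$\mu\in\mathcal V^C_+$ agrees on a right half line with a potential from
$\mathcal R(K)$. Let $\epsilon,x_0>0$. Then there is a real $W$, compactly
supported in $(x_0,\infty)$ and with $\|W\|_\infty<\epsilon$, such that
$m=M(0,\cdot\,;\mu)$ and $\widetilde m=M(0,\cdot\,;\mu+W)$ satisfy
\[
\gamma(m(t),\widetilde m(t))<\epsilon\quad(t\in K_1),\qquad
\im\widetilde m(t)<\epsilon\quad(t\in K_2)
\]
outside a set of measure less than $\epsilon$.
\end{Lemma}
\begin{proof}
We will shrink $K$ twice, by sets of arbitrarily small measure. Choose
$x_k\to\infty$ such that $S_{x_k}\mu\to\nu$ and $|S_{x_k}\mu|$ converges to a
measure without an atom at $0$. Since $K\subset\Sigma_{ac}(\mu)$, \eqref{rem}
shows that $\nu\in\mathcal R(K)$. Write $n(z)=M(0,z;\nu)$. By (M3) and Lemma
\ref{Lharm}(b), $M(x_k,t;\mu)\to n(t)$ in measure on $K$. After passing to a
subsequence and shrinking $K$, we may assume that this convergence is uniform,
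and that $m(t)$ and $n(t+iy)$, for $t\in K$ and $0\le y\le1$, lie in a compact
subset of $\C^+$.

\textit{Step 1: Choice of the bumps.}
Let $f(x,z)$ be the solution for $\nu$ with $f(0)=1$, $f'(0)=n(z)$. For almost
every $t\in K$, we have $|f|^2+|f'|^2=2u(t)\im n(t)$, where $u$ is the function
\eqref{defu} for $\nu$, with $G=1$. Since $u(i)$ is bounded by (M2), the integral
$\int_K(|f|^2+|f'|^2)\,dt$ is bounded in $x$. So
\[
I_w(t)=\frac1{\im n(t)}\int_0^\infty w(x)f(x,t)^2\,dx
\]
converges almost everywhere on $K$ if $w$ decays exponentially. Let
$g=f(\cdot,\zeta)$, with $\zeta\in\C^+$, and $f=f(\cdot,t)$. Integrating
$((f'g-fg')^2)'=(\zeta-t)((f^2g^2)'-2(g^2)'f^2)$, we find that
\[
2\int_0^\infty(g^2)'f^2\,dx=\frac{(n(t)-n(\zeta))^2}{\zeta-t}-1 .
\]
The same holds with $g,\zeta,n(\zeta)$ replaced by their conjugates, and then the
numerator is bounded away from zero.

Let $y>0$ be small. Let $\zeta-iy$ range over a maximal $y$-separated subset of
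$K_2$, which has $O(1/y)$ elements. Let $w_1,\ldots,w_d$ be the real and
imaginary parts of the corresponding functions $(g^2)'$. These are bounded, and
$S=\sum_i|I_{w_i}|^2$ satisfies
\begin{equation}\label{S}
S\le c/y\quad\text{on }K_1,\qquad S\ge c'/y^2\quad\text{on }K_2,
\end{equation}
with $c,c'>0$ independent of $y$. After shrinking $K$ once more and changing the
constants by a factor of two, we can cut off the $w_i$ to a bounded interval
$(0,a)$ and keep \eqref{S}. We choose $a$ so that it is not an atom of
$\lim|S_{x_k}\mu|$. Then, uniformly on $K$ as $\beta\to0+$,
\begin{equation}\label{gi}
\gamma_i(t):=\gamma\bigl(M(0,t;\nu+\beta w_i),n(t)\bigr)
=\beta|I_{w_i}(t)|+O(\beta^2).
\end{equation}

\textit{Step 2: The effect of one distant bump.}
Let $\mu_1$ be a bounded, compactly supported perturbation of $\mu$. Let $m_1$
and $m_{1,k}$ be the functions $M(0,\cdot)$ of $\mu_1$ and
$\mu_1+\beta w_i(\cdot-x_k)$. Suppose that $\varphi(t,q)$ is measurable in $t$,
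continuous in $q$, and bounded for $q$ in compact subsets of $\C^+$. We claim
that
\begin{equation}\label{avg}
\lim_{k\to\infty}\int_K\varphi(t,m_{1,k}(t))\,dt=
\int_K\varphi^\circ(t,m_1(t))\,dt ,
\end{equation}
where $\varphi^\circ(t,q)$ is the mean of $\varphi(t,\cdot)$ over the hyperbolic
circle with center $q$ and radius $\gamma_i(t)$.

Put $\xi_k(z)=T(0,x_k;z;\mu_1)\infty$. The isometry $T(x_k,0;t;\mu_1)$ maps the
triple $m_1(t),m_{1,k}(t),\xi_k(t)$ to a triple that converges to
$n(t),M(0,t;\nu+\beta w_i),\infty$, uniformly on $K$. So, up to an error that
tends to zero, $m_{1,k}(t)$ lies on the circle in question, at a fixed oriented
angle from the direction of the boundary point $\xi_k(t)$.

The $\xi_k$ are Herglotz functions that are real on $\R$ and converge to $m_1$
on $\C^+$. Compose them with the harmonic extension of a function
$\psi\in C(\R\cup\{\infty\})$. This gives a bounded, convergent sequence of
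harmonic functions. Hence $\psi(\xi_k(t))\to\int\psi\,d\omega_{m_1(t)}$, weak $*$
in $L_\infty(K)$. By density, this extends to test functions in
$L_1(K;C(\R\cup\{\infty\}))$. Since $\omega_{m_1(t)}$ is the uniform distribution
of directions at $m_1(t)$, \eqref{avg} follows.

\textit{Step 3: Many bumps.}
Taking the mean over a circle of radius $\gamma_i$ multiplies the function
$\cosh\gamma(\cdot,m(t))$ by $\cosh\gamma_i$. It multiplies $(\im q)^{1/2}$ by
\[
\lambda_i=\frac1{2\pi}\int_0^{2\pi}
(\cosh\gamma_i-\sinh\gamma_i\cos\vartheta)^{-1/2}\,d\vartheta
=1-\frac{\gamma_i^2}{16}+O(\gamma_i^3).
\]
Add each bump $\beta w_i$ exactly $N=\lfloor y^{3/2}\beta^{-2}\rfloor$ times. We
do this one bump at a time, with disjoint supports to the right of $x_0$. At each
stage, apply \eqref{avg} to the two functions above, restricted to $K_1$ and
$K_2$ and weighted with the product of the factors of the bumps that are still to
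come. If the positions increase fast enough, then, with errors as small as we
please,
\begin{align*}
\int_{K_1}\cosh\gamma(\widetilde m,m)\,dt&\approx
\int_{K_1}\prod_i(\cosh\gamma_i)^N\,dt,\\
\int_{K_2}(\im\widetilde m)^{1/2}\,dt&\approx
\int_{K_2}(\im m)^{1/2}\prod_i\lambda_i^N\,dt .
\end{align*}
By \eqref{gi}, the products converge uniformly to $\exp(y^{3/2}S/2)$ and
$\exp(-y^{3/2}S/16)$ as $\beta\to0$. So if we take first $y$ and then $\beta$
small, \eqref{S} shows that the two integrals are arbitrarily close to $|K_1|$
and $0$, respectively. Chebyshev's inequality finishes the proof.
\end{proof}

\section{Main results and their proofs}
We can now state and prove the basic result.

\begin{Theorem}\label{Tstab}
Let $A$ be a bounded Borel set and $C,\epsilon>0$. There are $\delta>0$ and a
compact set $A'\subset A$ with $|A\setminus A'|<\epsilon$ such that the following
holds. If $\mu\in\mathcal V^C$ and
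\[
d\bigl(S_x\mu,\mathcal R(A)\cap\mathcal V^C\bigr)<\delta
\quad\text{for all }x\in\R,
\]
then there is a real $W$ with $\|W\|_\infty<\epsilon$ and
$\mu+W\in\mathcal R(A')$.
\end{Theorem}
\begin{proof}
Let $A\subset[-R,R]$, $R\ge1$. By Egorov's theorem, there is a compact
$E_0\subset A$ with $|A\setminus E_0|<\epsilon/2$ on which
$\omega_{t+iy}(A^c)\to0$ uniformly as $y\to0$. By Lemma \ref{Lharm}(a),
$r(t+iy;\nu)\to0$ uniformly in $t\in E_0$ and $\nu\in\mathcal R(A)$. Choose
$y_0\le1$ so that this quantity is at most $\alpha/2$ for $y\le y_0$.

Next, take $\epsilon_0\le\alpha/2$ small enough for Proposition \ref{Pstep}, with
the data $C+1,R,y_0$. With $\epsilon_{n+1}=\epsilon_n^{11/10}$, we also require
that
\[
\sum_n\epsilon_n^{1/2}<\min\{\alpha,\epsilon\},\qquad
\sum_n\frac{cR}{\ln\epsilon_n^{-1}}<\frac\epsilon2 .
\]
Then take $\ell_0\le\epsilon_0$ so that $r(t+i\ell_0;\nu)\le\epsilon_0/2$ for
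$t\in E_0$, $\nu\in\mathcal R(A)$. Finally, by (M4) and compactness, there is a
$\delta>0$ such that every $\mu$ as in the theorem satisfies
\[
r(t+i\ell_0;\mu)\le\epsilon_0,\qquad r(t+iy;\mu)\le\alpha\qquad
(t\in E_0,\ \ell_0\le y\le y_0).
\]

Now apply Proposition \ref{Pstep} repeatedly, with
$\ell_{n+1}=\epsilon_n^{1/5}\ell_n\le\epsilon_{n+1}$. After $n$ steps, we have a
potential in $\mathcal V^{C+1}$ and a set $E_n$ on which
$r(t+i\ell_n)\le\epsilon_n$ and
\[
r(t+iy)\le
\begin{cases}
\alpha+\sum_{k<n}\epsilon_k^{1/2}&\ell_0\le y\le y_0,\\[2pt]
\sum_{m\le k<n}\epsilon_k^{1/2}&\ell_{m+1}\le y\le\ell_m,\ m<n .
\end{cases}
\]
These bounds are at most $2\alpha$, so the iteration continues. The sum $W$ of
the perturbations satisfies $\|W\|_\infty<\epsilon$, and $A'=\bigcap E_n$
satisfies $|A\setminus A'|<\epsilon$. By (M2), the bounds pass to the limit. Thus
$r(t+iy;\mu+W)\to0$ as $y\to0$ for all $t\in A'$, and
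$\mu+W\in\mathcal R(A')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $\omega(\mu+W)=\omega(\mu)$ if $W\to0$, (b) implies (a) by \eqref{rem}.

Assume (a). The Borel sets $\Sigma$ with $\omega(\mu)\subset\mathcal R(\Sigma)$
are closed under countable unions. So there is a largest one, up to null sets.
Call it $\Sigma$; we may assume that $A\subset\Sigma$.

\textit{Step 1: Reflectionless tails.}
For $k=1,2,\ldots$, let $\nu_k\in\omega(\mu)$ be a point closest to $S_k\mu$. Fix
a continuous $0\le\varphi\le1$ with $\varphi=0$ on $(-\infty,-1]$ and $\varphi=1$
on $[0,\infty)$. Define $\mu_k\in\mathcal V^{2C}$ by
\[
S_k\mu_k=\varphi\,S_k\mu+(1-\varphi)\nu_k .
\]
Then $\mu_k=\mu$ on $[k,\infty)$, and $\sup_xd(S_x\mu_k,\omega(\mu))\to0$. To
check this, consider sequences for which $x-k$ tends to $\infty$, tends to
$-\infty$, or stays bounded. In the first case, $S_x\mu_k$ is asymptotic to
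$S_x\mu$. In the other two cases, it is asymptotic to $S_{x-k}\nu_k$.

Theorem \ref{Tstab} now provides functions $W_k$ with $\|W_k\|_\infty\to0$ and
sets $\Sigma_k\subset\Sigma$ such that $\mu_k+W_k\in\mathcal R(\Sigma_k)$ and
$|(\Sigma\setminus\Sigma_k)\cap[-R,R]|\to0$ for every $R$. Let $M_k$ be the
function $M$ of $\mu_k+W_k$. For $z\in\C^+$, (M2) shows that
$\gamma(M_k(x,z),M_l(x,z))\to0$ as $k,l\to\infty$, uniformly in
$x\ge\max\{k,l\}$. By Lemma \ref{Lharm}(b), we can therefore find
$k_1<k_2<\ldots$ with the following two properties. First,
$|(\Sigma\setminus\Sigma_{k_n})\cap[-n,n]|<2^{-n}$. Second, for each
$x\ge k_{n+1}$,
\begin{equation}\label{switch}
\gamma\bigl(M_{k_n}(x,t),M_{k_{n+1}}(x,t)\bigr)<2^{-n}
\end{equation}
for $t\in\Sigma\cap[-n,n]$ outside a set of measure $2^{-n}$, which may depend on
$x$.

\textit{Step 2: The construction.}
We define points $x_n\ge k_n$ and bounded functions $V_n$ on $(0,\infty)$ with
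$V_n=W_{k_n}$ on $(x_n,\infty)$. Start with $x_1=k_1$ and $V_1=W_{k_1}$.

Given $V_n$, choose compact subsets $K_1\subset\Sigma_{k_n}\cap A$ and
$K_2\subset\Sigma_{k_n}\setminus A$ of $[-n,n]$ that cover $\Sigma\cap[-n,n]$ up
to measure $2^{-n}$. Apply Lemma \ref{Lsparse} to $\mu+V_n$, with
$\epsilon=2^{-n}$ and $x_0=x_n$, and call the resulting potential
$\mu+\widetilde V_n$. Its spectral measure has density less than $2^{-n}/\pi$ on
most of $K_2$. After discarding a null set that supports the singular part, we
find a compact $L_n\subset K_2$ with $|K_2\setminus L_n|<2^{-n}$ whose spectral
measure is less than $n2^{-n}$.

This last inequality persists for all potentials that agree with
$\mu+\widetilde V_n$ on a sufficiently long interval $(0,x_{n+1}]$. Indeed, we
are in the limit point case, so the spectral measures converge vaguely as the
interval grows, and the measure of a compact set is upper semicontinuous. Choose
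such an $x_{n+1}\ge k_{n+1}$, to the right of $x_n$ and of the support of
$\widetilde V_n-V_n$. Put $V_{n+1}=\widetilde V_n$ on $(0,x_{n+1}]$ and
$V_{n+1}=W_{k_{n+1}}$ on $(x_{n+1},\infty)$.

The limit $V=\lim V_n$ satisfies $|V|\le\|W_{k_n}\|_\infty+2^{-n}$ on
$(x_n,x_{n+1}]$, so $V\to0$.

\textit{Step 3: The spectrum.}
Let $\varrho$ and $\varrho_n$ be the spectral measures of $\mu+V$ and $\mu+V_n$,
and let $m_n=M(0,\cdot\,;\mu+V_n)$. The potentials $\mu+\widetilde V_n$ and
$\mu+V_{n+1}$ have the same transfer matrix over $(0,x_{n+1}]$, and for real $t$
this is an isometry. So Lemma \ref{Lsparse} and \eqref{switch} show that
$\gamma(m_n(t),m_{n+1}(t))<2^{1-n}$ on $A\cap[-n,n]$, outside a set of measure
$3\cdot2^{-n}$. By the Borel--Cantelli lemma, $m_n(t)$ converges to a point
$m_\infty(t)\in\C^+$ for almost every $t\in A$. For compact $K\subset A$, vague
convergence and Fatou's lemma give
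\[
\varrho(K)\ge\limsup_{n\to\infty}\varrho_n(K)\ge
\frac1\pi\int_K\im m_\infty(t)\,dt .
\]
Hence $A\subset\Sigma_{ac}(\mu+V)$.

Almost every $t\in\Sigma\setminus A$ lies in all but finitely many of the $L_n$.
The set of such points is $\varrho$-null because $\varrho(L_n)\to0$. So
$\Sigma_{ac}(\mu+V)$ does not meet $\Sigma\setminus A$. Moreover,
$\Sigma_{ac}(\mu+V)\subset\Sigma$, by \eqref{rem} and the maximality of $\Sigma$.
We have shown that $\Sigma_{ac}(\mu+V)=A$.

Finally, choose a smooth $W$ with $W\to0$ and $W-V\in L_1(0,\infty)$. Both
operators have form domain $H_0^1(0,\infty)$, and multiplication by $|W-V|^{1/2}$
is Hilbert--Schmidt from this space to $L_2$. So the resolvents differ by a trace
class operator, and $\Sigma_{ac}$ is unchanged by the Kuroda--Birman theorem
\cite[Theorem XI.9]{RS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The conditions are necessary by \eqref{rem} and the general properties of
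$\omega$ limit sets.

For the converse, we concatenate chains, as Bowen does in \cite{Bow}. Chain
transitivity gives a sequence $\nu_i\in\Omega$, all of whose tails are dense in
$\Omega$, and times $t_i\to\infty$, $t_i\ge3$, with
$d(S_{t_i}\nu_i,\nu_{i+1})\to0$. Put $a_i=\sum_{j<i}t_j$. Let $\varphi_i$ be a
continuous partition of unity on $(0,\infty)$, with $\varphi_i$ supported in
$[a_i-1,a_{i+1}+1]$, and define
\[
\mu_0=\sum_i\varphi_i\,S_{-a_i}\nu_i\in\mathcal V^{2C}_+ .
\]
Then $d(S_{a_i+t}\mu_0,S_t\nu_i)\to0$ as $i\to\infty$, uniformly in
$0\le t\le t_i$. So $\omega(\mu_0)=\Omega\subset\mathcal R(A)$. Theorem \ref{T1}
supplies a bounded $W\to0$ with $\Sigma_{ac}(\mu_0+W)=A$, and $\mu=\mu_0+W$ has
the required properties.
\end{proof}

\end{document}
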